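# Critical Ising model on random triangulations: convergence to Liouville quantum gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Turunen described the phase transition of Ising-decorated triangulations through local limits and interface lengths. At the critical temperature they found a law predicted by Liouville quantum gravity (LQG) with parameter $\gamma=\sqrt3$. We prove that the critical triangulation itself converges to this geometry: the infinite critical Ising triangulation, with its rescaled graph distance and counting measure, converges to the $\sqrt3$-quantum cone in the local Gromov–Hausdorff–Prokhorov topology. The starting point is an exact encoding of the model by independent letters, which gives it a mating-of-trees description.

## 1 Introduction

Kazakov and Boulatov [Kaz86, BK87] solved the Ising model on random lattices and found that at the critical temperature the spins change the exponents of the lattice. The agreement of these exponents with the continuum computation of [KPZ88] led to a prediction: large critical Ising triangulations should approximate the LQG surface of parameter $\gamma=\sqrt3$.

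Building on the enumeration of Bernardi and Bousquet-Mélou [BBM11], Albenque, Ménard and Schaeffer [AMS21] constructed the local limit of the model in the plane. Chen and Turunen [CT20, CT23] constructed half-plane limits and obtained scaling limits related to the length of an interface, in agreement with LQG. See [Tur20, AM22] for further results on interfaces and clusters. These works do not give scaling limits for graph distances.

The LQG metric was constructed in [DDDF20, DFG+20, GM21], and Gwynne and Miller conjectured that it describes distances in decorated maps [GM21, Conjecture 1.7]. Metric convergence for undecorated maps goes back to [LG13, Mie13]. A recent preprint [OAI26] treats tree-weighted maps and the self-dual Fortuin–Kasteleyn (FK) maps of Sheffield [She16], whose face degrees are unconstrained. It starts from the known encodings of these models by walks. Ising triangulations are not self-dual and are not covered. As noted in [AMS21], they seemed to lie outside the mating-of-trees framework altogether. In this paper we prove the prediction for them in infinite volume.

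**Ising-triangulations.** All maps are planar and rooted, and may have loops and multiple edges. Let $\mathbb P_k$ be the law of a triangulation of the sphere with $2k$ faces, chosen with weight $\sum_\sigma \nu_c^{m(\sigma)}$. Here $\sigma$ ranges over spin configurations on the faces, $m(\sigma)$ counts monochromatic edges, and $\nu_c=1+2\sqrt7$ is the critical value of [CT23]. Put $\nu_*=1+1/\sqrt7$, and let $T_{\mathfrak g}$ be the Tutte polynomial of the dual cubic map $\mathfrak g$. The above weight and its analogue for spins on vertices at parameter $\nu_*$ equal, respectively,
$$2(\nu_c-1)^{2k-1}\,T_{\mathfrak g}(\nu_*,\nu_c)\qquad\text{and}\qquad 2(\nu_*-1)^{k+1}\,T_{\mathfrak g}(\nu_*,\nu_c).$$
So both critical models give the same random triangulation. By [AMS21, Theorem 1], $\mathbb P_k$ converges locally to the law of an infinite triangulation $\mathfrak t_\infty$. Our only enumerative input is the following consequence of [BBM11] and [AMS21, Section 2.2]:
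$$\sum_{\mathfrak g\text{ with }2k\text{ vertices}}T_{\mathfrak g}(\nu_*,\nu_c)\asymp \big(\sqrt7/\rho_*\big)^{k}\,k^{-7/3},\qquad \rho_*=\frac{25\sqrt7-55}{864}.\tag{1}$$

**The scaling limit.** Let $h$ be the field of a $\gamma$-quantum cone with $\gamma=\sqrt3$. Let $D_h$ and $\mu_h$ be its metric and area measure, and let $d$ be the dimension of $\sqrt3$-LQG. We write $\operatorname{dist}$ for graph distance.

**Theorem 1 (Convergence to the quantum cone).** *There is a deterministic sequence $(a_n)$, regularly varying with index $1/d$, such that*
$$\Big(V(\mathfrak t_\infty),\ a_n^{-1}\operatorname{dist},\ n^{-1}\textstyle\sum_v\delta_v,\ \mathrm{root}\Big)\longrightarrow(\mathbb C,D_h,\mu_h,0)$$
*in distribution for the local Gromov–Hausdorff–Prokhorov topology.*

**Encoding and exploration.** In Section 2 we build from i.i.d. letters a walk $(L_i,R_i)_{i\in\mathbb Z}$ with stationary increments. It encodes a triangulation $\mathfrak t$ with a spanning tree, whose contour visits the vertices $(v_i)_{i\in\mathbb Z}$.

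**Theorem 2 (Mating of trees).** *Conditionally on the letter at time $0$ creating a triangle, the map $\mathfrak t$ rooted at a uniform corner of this triangle has the law of $\mathfrak t_\infty$. Moreover, $n^{-1/2}(L_{\lfloor nt\rfloor},R_{\lfloor nt\rfloor})_{t\in\mathbb R}$ converges in distribution to a Brownian motion with covariance*
$$\frac1{\nu_*}\begin{pmatrix}2/7&1/\sqrt7\\ 1/\sqrt7&1\end{pmatrix}.$$

The correlation is $1/\sqrt2=-\cos(\pi\gamma^2/4)$. This is the correlation of the boundary length process $Z$ of a space-filling $\mathrm{SLE}_{16/3}$ curve $\eta$ on the cone. We denote by $Z^n$ the rescaled walk, with each coordinate multiplied by a constant so that $Z^n\to Z$.

**Theorem 3 (Joint convergence).** *Let $\mathfrak a(n)=\mathbb E\operatorname{dist}(v_0,v_{\lfloor n\rfloor})/\mathbb E D_h(0,\eta(1))$. Jointly with $Z^n\to Z$, we have*
$$\mathfrak a(n)^{-1}\operatorname{dist}(v_{\lfloor ns\rfloor},v_{\lfloor nt\rfloor})\longrightarrow D_h(\eta(s),\eta(t))$$
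*in distribution, locally uniformly in $(s,t)$. For fixed $s,t$, all moments converge.*

**Remark 4.** We do not show that $a_n/n^{1/d}$ converges, and we do not treat finite spheres or disks. The convergence of the spin interfaces to $\mathrm{SLE}_3$, raised in [CT23], is not proved here either.

**Relation to earlier methods.** The encoding is a relative of Sheffield's inventory model, and the covariance computation adapts his [She16]. The symmetry that he uses is absent, and (1) replaces it.

The identification of the metric rests on the ideas of Gwynne and Miller [GM20, GM21], with prescribed sets of scales as in [DG23]. For maps, this scheme appears in [OAI26]. That work uses local conditional laws obtained from resolution instructions and height smoothing, annuli at prescribed quantum scales, rigidity through shortcuts, and record and first-failure arguments. Sections 4 and 5 have the same architecture, but use no result of that preprint. The new ingredients are the encoding and its invariance principle, the smoothing of heights through Cauchy-distributed forests, and the tightness argument along branches of the dual tree.

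**Outline.** Section 2 proves Theorem 2, and Section 3 gathers the continuum inputs. Section 4 shows that subsequential limits of path costs depend locally on $(h,\eta)$. Section 5 identifies these limits with multiples of $D_h$. Section 6 controls individual vertices and proves Theorems 1 and 3. Appendix A proves a lemma on Brownian motion.

## 2 Encoding by independent letters

### 2.1 The word and its map

Let $(\omega_i)_{i\in\mathbb Z}$ be i.i.d. letters with
$$\mathbb P(\mathtt o)=\frac5{14\nu_*},\qquad \mathbb P(\mathtt c)=\frac1{7\nu_*},\qquad \mathbb P(\mathtt n)=\frac1{2\nu_*},\qquad \mathbb P(\mathtt f)=\varphi:=1-\frac1{\nu_*}=\frac1{\sqrt7\,\nu_*}.$$
Read from left to right, they act on a stack of planted binary trees.

- $\mathtt o$ pushes a single leaf, declared *open*.
- $\mathtt c$ pushes a single leaf and matches it with the most recent open leaf, which ceases to be open.
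- $\mathtt n$ joins the two top trees under a new node.
- $\mathtt f$ acts as $\mathtt{cn}$ if the top tree has an open leaf, and is then called *effective*. Otherwise it does nothing, and is called *idle*.

Formally, let $L_0=R_0=0$. The increments of $R$ for $\mathtt o,\mathtt c,\mathtt n,\mathtt f$ are $1,1,-1,0$. Let $\operatorname{par}(i)=\max\{j<i:R_j<R_i\}$, so that the top tree at time $i$ is built during $(\operatorname{par}(i),i]$. The increment of $L$ is $1$ for $\mathtt o$, is $-1$ for $\mathtt c$ and for an effective $\mathtt f$, and is $0$ otherwise. An $\mathtt f$ at time $i+1$ is effective if and only if $L_j<L_i$ for some $j\in[\operatorname{par}(i),i]$. This recursion involves only the letters of the top tree. In particular, the trees on the stack at time $0$ are i.i.d., together with their increments of $L$.

Gluing matched leaves produces a cubic planar map with a spanning tree. Its dual is $\mathfrak t$, and $L$ is the contour function of the complementary spanning tree of $\mathfrak t$. Thus $v_i=v_j$ if and only if $L_i=L_j=\min_{[i,j]}L$, and the edges join $v_{\operatorname{par}(i)}$ to $v_i$. The invariance principle will show that $L$ is unbounded below in both time directions. Hence every leaf is matched, and every vertex is interior to the triangulated polygon built by some tree.

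A *path* is a sequence of times linked by *moves*. A move is an *identification* ($v_i=v_j$, cost $0$), a *chord* $\{\operatorname{par}(i),i\}$ (cost $1$), or a *step* $\{i-1,i\}$ (cost $1$). Graph distance is minimal cost.

Call $i\ge a$ *$a$-exposed* if both $L$ and $R$ attain their minimum over $[a,i]$ at $i$. An $\mathtt f$ that follows such a time is *$a$-external*. If $i$ is not $a$-exposed, then either $\operatorname{par}(i)\ge a$, or an $\mathtt f$ at time $i+1$ is necessarily effective. An external $\mathtt f$ leaves $L$ at its running minimum whatever its status. By induction, the letters after $a$ determine the height of $L$ above its running minimum from $a$, the exposed times, and the status of each non-external $\mathtt f$.

Let $L^a$ be the walk started from $0$ at time $a$ in which every $a$-external $\mathtt f$ is counted as effective. Let $N^a_i$ be the number of $a$-exposed times in $[a,i)$. Both depend only on the letters after $a$, and
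$$0\le L_i-L_a-L^a_i\le N_i^a .\tag{2}$$
Exposed times are running minimum times of the lazy simple random walk $R$, so $N^0_m=O(\sqrt m)$ in every $L^p$.

### 2.2 Closed words

Let $\mathcal C_k$ be the event that the three top trees at time $0$ have $2k-1$ nodes in total and that all their leaves are matched among themselves. Joining their roots to one more node then gives a rooted cubic map $\mathfrak g$ with $2k$ vertices and a spanning tree $\tau$.

**Lemma 5.** *We have $\mathbb P(\mathcal C_k)\asymp k^{-7/3}$. Given $\mathcal C_k$, the law of the dual of $\mathfrak g$ has a density with respect to $\mathbb P_k$ that is bounded above and below uniformly in $k$.*

*Proof.* Each pair $(\mathfrak g,\tau)$ comes from exactly one word without $\mathtt f$. It has $k+1$ letters $\mathtt o$, as many letters $\mathtt c$, and $2k-1$ letters $\mathtt n$. The other words for this pair arise from two operations. First, we may replace by $\mathtt f$ any factor $\mathtt{cn}$ whose $\mathtt c$ closes a leaf of its sibling tree. Let $e'$ be the number of such factors. Second, we may insert idle letters wherever the top tree has no open leaf.

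Summing over idle letters gives a factor $(1-\varphi)^{-1}=\nu_*$ after each remaining $\mathtt c$, and after each of the $i$ nodes that are created without an open leaf. Each replaceable factor then contributes $1+\varphi/(\frac17\cdot\frac1{2\nu_*})=\nu_c$. So $(\mathfrak g,\tau)$ has probability
$$\Big(\frac5{98\nu_*}\Big)^{k+1}(2\nu_*)^{1-2k}\,\nu_*^{\,i}\,\nu_c^{\,e'}.$$

Order the edges of $\mathfrak g$ by their last visit in the tour of $\tau$. Call an edge active if it is the last one in its fundamental cycle or cocycle. Bernardi's theorem [Ber08], applied to the reversed tour, states that $T_{\mathfrak g}(x,y)$ counts spanning trees with a weight $x$ per active tree edge and $y$ per active non-tree edge.

A tree edge is active exactly when its subtree is created without an open leaf. A non-tree edge is active exactly when the node carrying its second leaf is an ancestor of its first leaf. Unless that node is the root, this means that the edge gives a replaceable factor. So the two activities are $i$ and a number in $[e',e'+2]$. Since $5/(392\nu_*^3)=\rho_*/\sqrt7$, the lemma follows from (1). ∎

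### 2.3 Proof of Theorem 2

**Zero drift.** Let $\delta=\mathbb EL_1$. By (2), the increments of $L$ over consecutive blocks of length $m$ are bounded above and below by i.i.d. variables with means $\delta m+O(\sqrt m)$. Taking $m$ large shows that $\mathbb P(|L_{-j}+\delta j|>\varepsilon j)$ decays exponentially in $j$. On $\mathcal C_k$ we have $L_{-j}=0$ for some $j\ge k$. Lemma 5 therefore forces $\delta=0$.

**Second moments.** Put $\bar L_j=-L_{-j}$ and $\bar R_j=-R_{-j}$. Let $J$ be the first $j\ge1$ for which one of them equals $1$, and let $I=\mathbf 1\{\bar L_J=1\}$. An $\mathtt f$ at time $1$ is effective exactly when $I=1$. With $\varpi=\mathbb EI$, zero drift reads $\varphi\varpi=3/(14\nu_*)$. The conditional mean of $L_1$ given the past is then $\varphi(\varpi-I)$.

The event $\{J>j\}$ says that $0$ is $(-j)$-exposed. So $\{J=j\}$, and the value of $I$ on it, depend only on the letters in $(-j,0]$. Earlier increments of $(L,R)$ are centred and independent of these letters. Hence we may replace $m$ by $J\wedge m$ in the expectations of $\bar L_m$, $I\bar L_m$, $\bar R_m$ and $I\bar R_m$.

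Both $\bar L_J$ and $\bar R_J$ are at most $1$, while $\bar L_m,\bar R_m\le0$ on $\{J>m\}$. It follows that
$$\alpha_m:=\mathbb E\big[I|\bar L_m|;J>m\big]\quad\text{and}\quad\beta_m:=\mathbb E\big[(1-I)|\bar R_m|;J>m\big]$$
lie in $[0,1]$. It also follows that $\mathbb E[I\bar L_m]=\varpi-\alpha_m+o(1)$ and $\mathbb E[I\bar R_m]=-(1-\varpi)+\beta_m+o(1)$. Now $\mathbb EL_1^2=\frac1{2\nu_*}+\varphi\varpi$ and $\mathbb EL_1R_1=\varphi\varpi$. By stationarity,
$$\begin{aligned}\mathbb EL_{m+1}^2-\mathbb EL_m^2&=\tfrac2{7\nu_*}+2\varphi\alpha_m+o(1),\\ \mathbb EL_{m+1}R_{m+1}-\mathbb EL_mR_m&=\varphi(1-\beta_m)+o(1).\end{aligned}\tag{3}$$
Also $\mathbb ER_m^2=m/\nu_*$. Thus $\mathbb EL_m^2=O(m)$, and
$$\liminf_{m\to\infty} m^{-1}\,\mathbb E(L_m-cR_m)^2\ge\tfrac1{7\nu_*}\qquad\text{for every }c\in\mathbb R.\tag{4}$$

**Tightness.** By (2), the conditional mean of $|L_{\tau+j}-L_\tau|$ given the past of a stopping time $\tau$ is at most $C\sqrt j$. Ottaviani's argument gives a constant $C'$ such that, given the past, $\max_{j\le m}|L_j|$ exceeds $C'\sqrt m$ with probability at most $1/2$. Iterating this at successive exit times gives a uniform exponential tail for $m^{-1/2}\max_{j\le m}|L_j|$. So the rescaled walks are tight and their moments are bounded. Let $(\mathsf L,\mathsf R)$ be a subsequential limit.

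**Exposed times are rare.** The $0$-exposed times $\tau_0=0<\tau_1<\cdots$ form a renewal process. We claim that either $\mathbb P(\tau_1=\infty)>0$ or $\mathbb E|R_{\tau_1}|=\infty$.

Suppose not. Then $R_{\tau_k}/k$ has a finite negative limit, so $\tau_k/k^2$ is tight. The random walk $L^0_{\tau_k}$ has nonpositive steps and $L^0_{\tau_k}/k$ is tight, so its steps are integrable. Since $L^0_{\tau_k}\le L_{\tau_k}\le0$, stationarity gives
$$0\le \mathsf L_s-\mathsf L_t\le C(\mathsf R_s-\mathsf R_t)$$
whenever $s$ is rational and $t$ is the first time after $s$ at which $\mathsf R$ hits some lower level.

For fixed $y>0$, let $s_y<0<t_y$ be the visits of $\mathsf R$ to $-y$ that are closest to $0$. Taking $s=0$ and then $s\downarrow s_y$ gives $\mathsf L_{s_y}=\mathsf L_{t_y}\in[-Cy,0]$. But $y\mapsto\mathsf L_{s_y}$ has stationary independent increments, because the trees on the stack are i.i.d. A bounded infinitely divisible variable is constant, so $\mathsf L_{s_y}=-cy$. Apply this from times $0$ and $1$ to a level below $\min_{[0,1]}\mathsf R$. We get $\mathsf L_1=c\,\mathsf R_1$, which contradicts (4).

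The claim and the law of large numbers give $N^0_m=o(\sqrt m)$ in probability, hence in $L^1$. Since $\mathbb EN_m^0=\sum_{j<m}\mathbb P(J>j)$, we get $\mathbb P(J>m)=o(m^{-1/2})$.

**The limit.** Split $\bar L_m$ into increments over dyadic blocks. The increment over $[2^i,2^{i+1}]$ is independent of $\{J>2^i\}$, so $\|\bar L_m\mathbf 1_{J>m}\|_2=O(m^{1/4})$. By Cauchy–Schwarz, $\alpha_m\to0$, and likewise $\beta_m\to0$. By (2) and $N_m^0=o(\sqrt m)$, the continuous process $(\mathsf L,\mathsf R)$ has independent increments. It is therefore a Brownian motion, and (3) gives its covariance.

**Identification of the map.** Fix a radius. With probability tending to $1$ as $m\to\infty$, the ball of this radius around a triangle created at time $i$ is interior to a polygon built during $[i-m,i+m]$. Frequencies of patterns of length $2m+1$ concentrate exponentially fast, so they still converge given $\mathcal C_k$. By Lemma 5, under $\mathbb P_k$ the proportion of corners that see a given ball converges in probability to the corresponding probability for $\mathfrak t$. Since $\mathbb P_k$ is invariant under rerooting, this identifies its local limit. ∎

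## 3 The continuum surface and its discrete approximation

Put $Q=2/\gamma+\gamma/2>2$ and $\xi=\gamma/d$. We use the following known results.

**Mating of trees** [DMS21]. In the circle average embedding, the restriction of $h$ to the unit disk is a whole-plane Gaussian free field (GFF) minus $\gamma\log|\cdot|$. For constant $j$, the field $h-j$ is again a quantum cone after a dilation. The curve $\eta$ is sampled independently of $h$ and is then parametrized by $\mu_h$, with $\eta(0)=0$. It is continuous, surjective and tends to infinity. The Brownian motion $Z=(\mathsf L,\mathsf R)$ determines $(h,\eta)$ up to a rotation, which we take uniform and independent.

Write $s\sim_L t$ if $\mathsf L_s=\mathsf L_t=\min_{[s,t]}\mathsf L$, and define $\sim_R$ likewise. Then $\eta(s)=\eta(t)$ if and only if a finite chain of these relations joins $s$ to $t$.

A *cut time from $a$* is a time $t$ at which both coordinates attain their minimum over the interval between $a$ and $t$. For fixed $a$, the curve fills one component of $\mathbb C\setminus\eta((-\infty,a])$ between any two consecutive cut times after $a$. These components form a quantum wedge of weight $2-\gamma^2/2$. In particular, the values of $\mathsf R_a-\mathsf R$ at these cut times form the range of a stable subordinator of index $2-4/\gamma^2=2/3$. The same statements hold in reversed time.

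**Locality of the curve.** The unparametrized curve is a function of an independent whole-plane GFF $\hat h$, defined modulo a fixed additive period [MS17]. The law of $(\hat h,\eta)$ is invariant under translations and dilations.

For a compact set $K$ in a bounded open set $U$, let $\eta_{K,U}$ be the finite list of the excursions of $\eta$ in $U$ that meet $K$, in chronological order. The *unordered* list is determined by $\hat h$ on any neighbourhood of $\overline U$ [GMS19, Lemma 2.4]. Quantum areas and lengths are local, so $\eta_{K,U}$ and $h|_U$ determine the parametrization of these excursions and the increments of $Z$ along them. This determination commutes with the coordinate change $h\mapsto h(z+r\,\cdot)+Q\log r$.

**The metric** [DFG+20, GM21]. $D_h$ is a length metric that induces the Euclidean topology, and on the cone $D_h(0,z)\to\infty$ as $z\to\infty$. We write $\operatorname{len}$ for its length. The internal metric $D_h(\cdot,\cdot\,;U)$ is determined by $h|_U$ and commutes with the same coordinate change. Adding a continuous function $f$ to $h$ multiplies the length element by $e^{\xi f}$.

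Locally away from $0$, we have $D_h(u,v;B(u,2|u-v|))\le C|u-v|^\chi$ for some $\chi>0$ and a random $C$ [DFG+20, Lemma 3.20]. By chaining, two points of a closed disk or rectangle can be joined inside it by a path of bounded length, and this length is small for small disks. Finally, $d\le3\sqrt2$ [DG20, Theorem 1.2]. We only need $d<6$.

Call $t$ a *left* (resp. *right*) *record* of a function that is at least its value at $t$ just before (resp. just after) $t$. Let $E_L(a)$ be the set of $t>a$ for which there are $s'\le s\le a$ with $s\sim_Lt$ and $s'\sim_Rt$. Define $E_R(a)$ symmetrically. Both sets are closed in $(a,\infty)$. The next lemma is proved in Appendix A.

**Lemma 6.** *Each of the following holds almost surely, also with the coordinates exchanged or time reversed.*

(a) *For fixed $a$ and $y>0$, the first time after $a$ at which $\mathsf L=\mathsf L_a-y$ is not a record of $\mathsf R$.*

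(b) *$E_L(a)\cap E_R(a)=\emptyset$ for all $a$.*

(c) *Let $a<b$ be rational and let $\Omega_{a,b}=\mathbb C\setminus\eta(\mathbb R\setminus(a,b))$. If an interval $I\subset(a,b)$ contains no cut time from $a$ or from $b$, then $\eta(I)$ meets only one component of $\Omega_{a,b}$.*

By (a), the relation $\sim_L$ is generated by limits of related pairs that form entire fibres of $\eta$. A two-point fibre is related by $\sim_L$ exactly when its first time is a right record of $\mathsf L$. Hence $h|_U$ and $\eta_{K,U}$ also determine $\sim_L$ and $\sim_R$ on the listed excursions.

For the rest of this section, suppose that $Z^n\to Z$ almost surely along a sequence. We say that the integer time $i$ is *located* at $\eta(i/n)$. Let $\mathbb S_a=[-a,a]^2$. A *box* is a pair $\mathfrak b=(z,r)$, and we write $\mathfrak bA=z+rA$. A *ring* of $\mathfrak b$ consists of four paths, one in each of the four rotations of $\mathfrak b([7,8]\times[-9,9])$ about $z$. Each path joins the two end portions of length $r/2$ of its rectangle. The cost of a ring is the sum of the four costs.

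**Lemma 7 (Topology).** *The following hold as $n\to\infty$.*

(a) *Limits of identifications and of chords are related by $\sim_L$ and by $\sim_R$, respectively. So the Euclidean size of moves tends to $0$ locally uniformly. Conversely, every relation $\sim_L$ or $\sim_R$ is a chain of at most two such limits.*

(b) *If $K$ is compact and connected, then the times located in $K$ are eventually joined by paths located in any given neighbourhood of $K$.*

(c) *Eventually, every ring of a given box $\mathfrak b$ is connected and separates $\mathfrak b\mathbb S_6$ from the complement of $\mathfrak b\mathbb S_9$.*

(d) *Suppose that a curve $P$ is covered by finitely many squares $\mathfrak b\mathbb S_5$ with $r\le\varrho$. Eventually, any union of rings, one for each box, contains a path whose ends are within $20\varrho$ of those of $P$.*

*Proof.* (a) The first assertion is clear. Local minima have distinct values, so for the converse we may assume that $\mathsf L>\mathsf L_s$ on $(s,t)$. We then take the discrete excursion above a slightly higher level. The same works for $\mathsf R$.

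(b) Cover $\eta^{-1}(K)$ by finitely many short open intervals. Since $K$ is connected, the relations connect these intervals to one another. Now use (a).

(c) Take two paths that traverse two rectangles crossing in the shape of a plus sign. Complete the picture to a drawing of $K_5$ in which this is the only crossing. If the paths had no common vertex, (a) and (b) would give a $K_5$ minor of the planar graph $\mathfrak t$. So they meet. This applies to consecutive sides of a ring. It also applies to a path from $\mathfrak b\mathbb S_6$ to the complement of $\mathfrak b\mathbb S_9$, which crosses one side of the ring transversally just before it first leaves $\mathfrak b\mathbb S_{33/4}$.

(d) Fill each ring by adding the vertices that it separates from a fixed distant vertex. Disjoint rings have nested or disjoint fillings. By (c), the maximal fillings form an overlapping chain along $P$, so their rings form a connected chain. By (b), a filling that contains an end of $P$ belongs to a box close to that end. ∎

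## 4 Local structure of the limiting costs

A *regime* consists of real numbers $n_k\to\infty$ and cost units $\mathfrak c_k>0$. No relation between them is assumed.

Take an independent Poisson process $\Pi$ on $\mathbb R\times\mathbb R_+$. For $\lambda\in\mathbb N$, the points with second coordinate at most $\lambda$ cut the rescaled time axis into closed *$\lambda$-cells*. For finite unions $S_1,S_2,S$ of $\lambda$-cells, consider the least cost, divided by $\mathfrak c_k$, of a path from $S_1$ to $S_2$ with all its times in $S$. These are countably many variables in $[0,\infty]$. We always pass to a subsequence along which they converge jointly with $(\Pi,Z^{n_k})$, and we use an almost sure representation.

For a compact set $K$, let $W(x,y;K)$ be the least limiting cost, in units $\mathfrak c_k$, of paths whose ends converge to $x,y$ and whose locations accumulate only in $K$. Equivalently, it is the increasing limit as $\lambda\to\infty$ of the above limit variables, with $S_1,S_2,S$ made of the cells that meet $\eta^{-1}(x)$, $\eta^{-1}(y)$ and $\eta^{-1}(K)$. In particular, further extraction does not change $W$. Write $W_K$ for the family of costs $W(\cdot,\cdot\,;K')$ with $K'\subset K$.

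**Proposition 8 (Locality).** *After a further extraction, there is a probability kernel $\mathcal K$ with the following properties.*

(a) *For $K\subset U$, the conditional law of $W_K$ given $(h,\eta)$ is $\mathcal K(h|_U,\eta_{K,U})$. The kernel commutes with translations and dilations.*

(b) *Given $(h,\eta)$, the families $W_K$ for disjoint compact sets $K$ are independent.*

(c) *The* shifted regime *$(e^{\gamma j}n_k,e^{\xi j}\mathfrak c_k)$ has the kernel obtained by applying $\mathcal K$ to $h+j$ and multiplying the costs by $e^{-\xi j}$.*

There are two difficulties. The gluing of two stretches of the word depends on their exact relative heights, and the status of an $\mathtt f$ may depend on distant letters. The following definition separates these data from the rest.

**Templates.** A *template* specifies:

- an ordered list of *runs*, each made of a given number of consecutive $\lambda$-cells, and a set $S$ of these cells;
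- two partitions of the runs, into $L$-classes and $R$-classes;
- a rational $\varepsilon>0$;
- for each run, an *instruction*, which is a step function from $[0,1]$ to $\{\text{effective},\text{idle}\}$ with rational jump points.

A *datum* $\zeta$ consists of the lengths and letters of the cells, and of an integer vector $\Delta$. This vector lists the differences of $L$ (resp. $R$) between the right ends of successive runs of an $L$-class (resp. $R$-class).

From $\zeta$ we compute costs as follows. In each run, rescaled to $[0,1]$, give the letters $\mathtt f$ that are external to the run the status prescribed by the instruction. Compute heights backward from the right end, and discard the first fraction $\varepsilon$ of the run. Define identifications and chords between times of $S$ by the rules of Section 2.1, inspecting only retained times of the same $L$-class or $R$-class, respectively. Let $O_n(\zeta)$ be the resulting vector of normalized least costs for unions of cells in $S$.

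Let $x_n(\zeta)$ consist of the rescaled lengths, the rescaled walks $(L^a,R-R_a)$ along the runs, and $\Delta/\sqrt n$. Under the *reference law* $\mathbb P'$, the lengths are rounded exponential variables, the letters are i.i.d., and $\Delta$ is a rounded Gaussian vector with covariance $n\,\mathrm{Id}$, all independently. There are countably many templates. We may therefore assume that for each of them $(x_n,O_n)$ converges under $\mathbb P'$ to some $(x,O)$. Let $\mathsf k(x,\cdot)$ be the conditional law of $O$ given $x$.

**Lemma 9.** *Place a template on deterministic cell indices, with at least one cell between successive runs, and read $\zeta$ from the word. In the limit, the conditional law of $O$ given $(\Pi,Z)$ is $\mathsf k(x,\cdot)$, where $x$ is read from $(\Pi,Z)$.*

*Proof.* **Shifting the heights.** Let $w=o(\sqrt n)$ be an integer vector. We construct two copies of $(\Pi,\omega)$ with the same scaling limit whose data agree with probability tending to $1$, except that $\Delta$ is replaced by $\Delta+w$. It suffices to change the displacement across one gap between runs by a given $(w_L,w_R)=o(\sqrt n)$.

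Read the word backward from the right end of this gap as a sequence of i.i.d. trees. By Theorem 2, the increment of $L$ over $\ell$ trees, divided by $\ell$, converges to a nondegenerate shifted Cauchy law. The increment over one tree takes the values $0$ and $\pm1$ with positive probability. So Gnedenko's local limit theorem applies.

Choose $\ell=o(\sqrt n)$ with $\ell\gg1+|w_L|+|w_R|$. Use the same first $\lfloor\delta\sqrt n\rfloor$ trees in both copies. Follow them with a block of $\ell$ trees in one copy and of $\ell+w_R$ trees in the other. By the local limit theorem, we can couple the two blocks so that their increments of $L$ differ by $w_L$ with probability tending to $1$. Use identical letters elsewhere.

For small $\delta$, the blocks lie in the last cell of the gap with high probability. Their numbers of letters differ by $o(n)$, and we add this difference to the length of that cell. That length has a density and is independent of the word seen from the end of the gap, so the cost in total variation is $o(1)$.

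Letters before the blocks have the same status in both copies. So do letters after the blocks, except possibly the letters $\mathtt f$ after the gap that are external to the start $a$ of the shared trees. Effective external letters accumulate only on $E_L(a)$, and idle ones only on $E_R(a)$. The two copies have the same limit $Z$. By Lemma 6(b), these statuses therefore also agree on bounded time intervals, with probability tending to $1$. Letting $\delta\to0$ slowly completes the coupling.

**Passing to the limit.** Let $\Phi$ and $\Psi$ be bounded continuous functions of $O$ and of $(\Pi,Z)$, respectively. Add to $\Delta$ an independent rounded Gaussian vector with covariance $\delta^2n\,\mathrm{Id}$. By the coupling, this changes $\mathbb E[\Phi(O_n)\Psi]$ by an amount that vanishes as $n\to\infty$ and then $\delta\to0$.

The new expectation equals $\mathbb E'[\Phi(O_n)g_n]$ for a density $g_n(\zeta)$. This density is that of the cell lengths, multiplied by the conditional expectation, given the runs, of $\Psi$ times a ratio of Gaussian weights. The letters outside the runs are independent of those inside, and external letters contribute $o(\sqrt n)$. Hence Theorem 2 gives $g_n-g^\delta(x_n)\to0$ in probability, where $g^\delta$ is the continuous function given by the same formula for $Z$. Scheffé's lemma for $\Psi=1$ gives uniform integrability.

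The limit is therefore $\mathbb E'[\mathsf k\Phi(x)\,g^\delta(x)]=\mathbb E[\mathsf k\Phi(x^\delta)\Psi]$, where $x^\delta$ is $x$ with the Gaussian noise added. The height differences in $x$ have a density given its other components, because they are linearly independent functions of the increments over the gaps. Translations are continuous in $L^1$, so we may let $\delta\to0$. ∎

*Proof of Proposition 8.* Let $S$ be the union of the $\lambda$-cells that meet $\eta^{-1}(K)$. As runs, take the components of the union of the cells that meet $S^+=\eta^{-1}(\eta(S))$. Choose $\varepsilon$ so that $S^+$ is interior to the retained parts. Generate the $L$-classes by linking two runs when a time of $S$ in one is related by $\sim_L$ to a time in the other, and similarly for $R$. On the retained part of a run starting at $a$, choose the instruction to be "effective" near $E_L(a)$ and "idle" near $E_R(a)$. This is possible by Lemma 6(b).

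For large $n$, this template gives the true heights on the retained parts. By Lemma 7(a), every true move from a time of $S$ ends in the interior of a retained part of the same class. So every true move within $S$ is found, and $\operatorname{par}$ is computed correctly on $S$. There is no false identification either. Indeed, the first time after $i\in S$ at which $L<L_i$ directly follows a time identified with $i$, so it is inspected. Hence $O_n$ is the vector of true costs.

Apply Lemma 9 to each of the countably many templates and placements. It shows that the conditional law of these limiting costs is $\mathsf k(x,\cdot)$. For large $\lambda$, the runs lie in the excursions of $\eta_{K,U}$. Then the template and $x$ are functions of $h|_U$, of $\eta_{K,U}$, and of the Poisson points on these excursions, and they do not depend on the Euclidean coordinates. Averaging over the Poisson points and letting $\lambda\to\infty$ gives (a).

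For disjoint compact sets and large $\lambda$, the runs are separated, and no class contains runs of two different sets. The corresponding parts of the datum are independent under $\mathbb P'$, so $\mathsf k$ is a product kernel. This gives (b).

Finally, the limit of the shifted regime is the same surface with field $h-j$ and costs $e^{-\xi j}W$. The proof of (a) applies in any embedding, which gives (c). ∎

## 5 Comparison with the LQG metric

This section is devoted to the following result.

**Proposition 10.** *There are a positive function $b(n)$ and constants $0<c_-<c_+<\infty$ with the following properties. For every $\varepsilon>0$,*
$$C_\varepsilon^{-1}(m/n)^{1/d+\varepsilon}\le b(m)/b(n)\le C_\varepsilon(m/n)^{1/d-\varepsilon}\qquad(1\le m\le n).\tag{5}$$
*Every regime $(n_k,b(n_k))$ has a subsequence along which, for a deterministic $c\in[c_-,c_+]$, almost surely*
$$W(x,y;K)\ge c\,D_h(x,y)\qquad\text{and}\qquad W(x,y;P)\le c\operatorname{len}(P)\tag{6}$$
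*for all compact sets $K$ and all curves $P$ from $x$ to $y$ in $\mathbb C\setminus\{0\}$.*

Fix a *reference box* $\mathfrak b_0$ with $\mathfrak b_0\mathbb S_{20}$ in the punctured unit disk. Let $\mathcal D$ be the interior of this square, and let $D=D_h(\cdot,\cdot\,;\mathcal D)$. After a coordinate change, the laws of $h$ on two such squares are equivalent, even if a constant is added. So Proposition 8 gives a *transfer principle*: an almost sure property of $(h,\eta,W)$ in $\mathcal D$ holds in every such square, and in rescaled form in every shifted regime.

### 5.1 Good annuli at prescribed levels

The *view of level $j$* of a box $(z,r)$ consists of the field $h(z+r\,\cdot)+Q\log r-j$, together with $\hat h$, $\eta$ and $e^{-\xi j}W$ in the rescaled coordinates. Let $\mathbb A=\mathbb S_{10}\setminus\operatorname{int}\mathbb S_1$. An event for views is *annular* if it depends only on:

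- the costs $W_{\mathbb A}$;
- the list $\eta_{\mathbb A,U}$ for $U=\operatorname{int}\mathbb S_{11}\setminus\mathbb S_{2/3}$;
- the two fields on $\mathbb A'=\operatorname{int}\mathbb S_{12}\setminus\mathbb S_{1/2}$.

Let $\mathbf P_j$ be the law of the level $0$ view of $\mathfrak b_0$ in the regime shifted by $j$. Its marginal $\mathbf P$ on the fields and the curve depends on neither $j$ nor the regime. By Proposition 8, its kernel for the costs is that of any view of level $j$.

Given an integer $T$, a set $\Sigma\subset[-5T,-T]\cap\mathbb Z$ is *admissible* if $|\Sigma|\ge T$. A *grid box* has radius $r=100^{-i}$ with $\sqrt T\le i\le C_0T$ and centre in $\frac r{10}\mathbb Z^2$.

**Lemma 11 (Covering).** *There are constants $\varepsilon_0,c_0,C_0>0$ with the following property. Let $\Sigma$ be admissible, and let $(E_j)_{j\in\Sigma}$ be annular events with $\mathbf P_j(E_j)\ge1-\varepsilon_0$. One can assign to some grid boxes a level $j(\mathfrak b)\in\Sigma$, determined by the fields outside $\mathfrak b\mathbb S_{20}$. Call such a box* good *if its view of that level is in $E_{j(\mathfrak b)}$.*

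*Then, for $K$ compact in the punctured unit disk, every point of $K$ lies in $\mathfrak b\mathbb S_1$ for at least $c_0T$ good boxes, with probability tending to $1$ as $T\to\infty$. The convergence is uniform in the regime, in $\Sigma$ and in the events.*

*Proof.* Suppose first that the $E_j$ depend only on the fields and have probability at least $1-\varepsilon_1$. For $x\in K$ and $i_0(K)\le i\le C_0T$, let $\mathfrak b_i=(z_i,r_i)$ have radius $100^{-i}$ and the grid centre closest to $x$. Then $\mathfrak b_{i+1}\mathbb S_{20}\subset\mathfrak b_i\mathbb S_{1/3}$, and there are $O(e^{CT})$ such sequences.

Let $\mathfrak h_i,\hat{\mathfrak h}_i$ be the harmonic extensions of the fields into $\mathfrak b_i\mathbb S_{20}$. Put $t_i=\mathfrak h_i(z_i)+Q\log r_i$ and
$$m_i=1+|t_{i+1}-t_i|+\operatorname{osc}_{\mathfrak b_i\mathbb S_{13}}\mathfrak h_i+\operatorname{osc}_{\mathfrak b_i\mathbb S_{13}}\hat{\mathfrak h}_i .$$
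Let $G_i$ be the supremum of $|\mathfrak h_i-\mathfrak h_{i-1}|+|\hat{\mathfrak h}_i-\hat{\mathfrak h}_{i-1}|$ over $\mathfrak b_i\mathbb S_{15}$. By the Markov property, the $G_i$ are independent with uniform Gaussian tails. Gradient estimates give $m_i\le C\sum_{l\le i+1}100^{l-i}(1+G_l)$, with a tight initial term at $l=i_0$. So for a large constant $C_1$, with high probability $\sum_im_i^2\le C_1T$ for all sequences.

The variance of $\mathfrak h_i(z_i)$ is at most $\log(1/r_i)+C$, there are $O(r_i^{-2})$ centres, and $Q>2$. So for large $C_0$, with high probability every sequence $(t_i)$ goes from above $-T$ to below $-5T$.

Let $M=2C_1$. Give $\mathfrak b_i$ the least level $j\in\Sigma$, if there is one, such that $|\mathfrak h_i+Q\log r_i-j|\le M$ and $\operatorname{osc}\hat{\mathfrak h}_i\le M$ on $\mathfrak b_i\mathbb S_{13}$. Each $j\in\Sigma$ lies in an interval $[t_{i+1},t_i]$, which contains at most $m_i$ integers. The indices with $m_i>M$ account for at most $C_1T/M=T/2$ integers. Hence at least $T/(2M)$ boxes of each sequence have a level.

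Given the fields outside such a box, its view on $\mathbb A'$ consists of zero-boundary fields plus bounded harmonic functions. By the Cameron–Martin theorem, these laws are uniformly absolutely continuous with respect to $\mathbf P$. So the conditional probability of failure is at most some $\delta$ that tends to $0$ with $\varepsilon_1$. Failure is determined by the fields outside the next box. Thus $T/(4M)$ failures have probability at most $2^{C_0T}\delta^{T/(4M)}$, which beats the union bound for small $\varepsilon_1$.

Now take general events. The field $\hat h|_{\mathbb A'}$ determines the list of excursions up to its order. Let $q>0$ be the least positive conditional probability of an order given this field. Let $F_j$ be the set of fields for which $E_j$ has conditional probability at least $1-\varepsilon_2$ for *every* order of positive probability. For any $\delta'>0$,
$$\mathbf P(F_j^c)\le\mathbf P(q<\delta')+\varepsilon_0/(\delta'\varepsilon_2).$$
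Given $\varepsilon_2$, this is at most $\varepsilon_1$ for small $\varepsilon_0$, so the first part applies to $F_j$. The true order has positive conditional probability in every box, since $(\hat h,\eta)$ has the same law in all boxes.

By Proposition 8(b), the events $E_j$ in the disjoint annuli of one sequence are conditionally independent. For small $\varepsilon_2$, another union bound leaves $T/(8M)$ good boxes in every sequence. Discarding the first $\sqrt T$ radii does not affect the conclusion. ∎

### 5.2 Chains of annuli

A *gate* is one of the four rotations $\Gamma$ of $[2,3]\times[-3,3]$, and $\Gamma^+$ is its open $\frac12$-neighbourhood. Below, $u$ and $v$ always lie on opposite long sides of a gate. A *$c$-shortcut* is such a pair with $W(u,v;\Gamma)<c\,D_h(u,v;\Gamma^+)$.

Fix $\Lambda$ so large that, with $\mathbf P$-probability at least $1-\varepsilon_0/4$, the view is *regular* in the following sense.

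- (R1) Any two points of a gate are joined inside it by a curve of length at most $\Lambda$, and always $D_h(u,v;\Gamma^+)\ge1/\Lambda$.
- (R2) The distance across $\mathbb S_5\setminus\mathbb S_4$ is at least $1/\Lambda$. Some circuit of length at most $\Lambda$ in $\mathbb S_9\setminus\mathbb S_6$ surrounds $\mathbb S_6$.

**Lemma 12.** *Suppose that a compact set $K\subset\mathcal D$ is covered by squares $\mathfrak b\mathbb S_1$ of grid boxes with regular views of levels at most $-T$. The following hold up to errors that tend to $0$ as $T\to\infty$, uniformly in the regime.*

(a) *If each view has a ring of limiting cost at most $a$, then every curve $P\subset K$ has a neighbouring path, with ends close to those of $P$, of limiting cost at most $a\Lambda\operatorname{len}(P)$.*

(b) *Let $0\le c<c'$. If $W\ge cD$ in $\mathcal D$ and no view has a $c'$-shortcut, then*
$$W(x,y;K)\ge\big(c+(c'-c)\Lambda^{-2}\big)D(x,y).$$

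*Proof.* (a) At the current point of $P$, choose a covering box, follow $P$ until it leaves $\mathfrak b\mathbb S_3$, and repeat. Each completed stage crosses a gate, so it has length at least $e^{\xi j}/\Lambda$. The ring of its box costs at most $ae^{\xi j}$. Now apply Lemma 7(d).

(b) Apply the same procedure to a sequence of paths of bounded cost. Each gate crossing has positive limiting cost, so the number of stages is bounded. Along a subsequence, the boxes are fixed and the ends $u_i,v_i$ of the crossings converge. Put $\Theta=\sum_iD_h(u_i,v_i;\Gamma_i^+)$, in the original coordinates. The limiting cost is at least $cD(x,y)+(c'-c)\Theta$. The circuits of the boxes used contain a curve from near $x$ to near $y$, so $D(x,y)\le\Lambda^2\Theta+o(1)$. ∎

### 5.3 Rigidity

We first show how to force a geodesic through a given pair of points. The next lemma is deterministic. It is stated in the coordinates of a view, and $D^f$ denotes the metric $D$ after $f$ has been added to the field.

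**Lemma 13.** *Assume* (R2) *and let $0<\kappa<1/(8\Lambda)$. Let $\Gamma$ be a closed rectangle with a neighbourhood $\Gamma^+\subset\mathbb S_3$, such that any two points are joined in $\Gamma$ by a curve of length at most $1/\Lambda$. Let $u,v$ lie on opposite sides of $\Gamma$, and let $x\ne y$ lie on $\partial\mathbb S_5$. Then there is $f\in C_c^\infty(\operatorname{int}\mathbb S_5\setminus\Gamma)$ with the following property.*

*Suppose that $x,y$ are points of $\mathbb S_5$ closest to $z_1,z_2\notin\mathbb S_9$, respectively, and that*
$$D(z_1,z_2)\ge D(z_1,x)+D(y,z_2)+2/\Lambda.\tag{7}$$
*Then every $D^f$-geodesic from $z_1$ to $z_2$ has a segment in $\mathbb S_5$ of length at least $D_h(u,v;\Gamma^+)-2\kappa$ whose ends are within $D^f$-distance $2\kappa$ of $u$ and $v$.*

*The function $f$, which we call* adapted*, can be taken in a fixed countable family. The choice involves only $h$ on $\mathbb S_6$ and remains valid for nearby $(x,y,u,v)$.*

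*Proof.* Choose $\alpha$ so small that the disks of radius $3\alpha$ about $x,y,u,v$ are disjoint, those about $u,v$ lie in $\Gamma^+$, and those about $x,y$ lie in $\mathbb S_6\setminus\mathbb S_4$. We also require the disks of radii $\alpha$ and $2\alpha$ to have internal diameter at most $\kappa$. Let $B_x,B_y$ be the open disks of radius $2\alpha$.

Choose disjoint polygonal arcs $J_1,J_2$ in $\operatorname{int}\mathbb S_5\setminus\Gamma$. The first joins $B(x,\alpha)$ to $B(u,\alpha)$, the second joins $B(v,\alpha)$ to $B(y,\alpha)$, and each avoids the other two disks of radius $3\alpha$. Writing $A^\delta$ for a closed $\delta$-neighbourhood, put
$$Y_1=J_1^\delta,\quad Y_2=\overline B(u,\alpha),\quad Y_3=\Gamma^\delta,\quad Y_4=\overline B(v,\alpha),\quad Y_5=J_2^\delta,\qquad Y=\textstyle\bigcup_iY_i.$$
Take $\delta<\alpha$ so small that non-consecutive members of the list $B_x,Y_1,\dots,Y_5,B_y$ are more than $3\delta$ apart, that $Y^\delta\subset\operatorname{int}\mathbb S_5$, and that $Y_3^\delta\subset\Gamma^+$.

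For $\delta'<\delta/4$, the *wall* is the set of points outside $B_x\cup B_y$ whose distance to $Y$ lies in $[\delta',\delta]$. Choose $f$ with $|f|\le M$ such that:

- $f=-M$ on $(J_1\cup J_2)^{\delta/2}$, and $f=M$ on the wall;
- $f\le0$ on $Y\cup B(x,\alpha)\cup B(y,\alpha)$, and $f\ge0$ outside $Y_1\cup Y_5$.

Take $M$ so large that the ends of each $J_i$ are within $D^f$-distance $\kappa$, and that every curve in the wall of Euclidean diameter at least $\delta/4$ has $D^f$-length more than $\Lambda$. Then take $\delta'$ so small that $Y_i^{\delta'}$ is within $D^f$-distance $\kappa$ of $Y_i$ for $i=2,4$. All these data can be taken rational, and the four points may move within the disks of radius $\alpha$.

We have $D^f(x,y)\le1/\Lambda+6\kappa$. By (7), $D^f(z_1,z_2)<D(z_1,z_2)-2\kappa$. By (R2), a $D^f$-geodesic has length at most $\Lambda$ in $\mathbb S_6$, so it has no segment of diameter $\delta/4$ in the wall.

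Consider its pieces outside $B_x\cup B_y$. A piece that meets $Y^{\delta'}$ stays in $Y^{\delta/2}$, so the first and last pieces avoid $Y$. Suppose that no piece joining the two disks meets $Y$. Cut the geodesic short inside each disk, from its first visit to its last. This gives a curve of $D$-length at most $D^f(z_1,z_2)+2\kappa$, a contradiction.

So some piece joins the two disks inside $Y^{\delta/2}$. Its successive visits to the sets $Y_i^{\delta'}$ change the index by at most one. It therefore has a segment from $Y_2^{\delta'}$ to $Y_4^{\delta'}$ inside $Y_3^\delta$, where $f\ge0$. This is the required segment. ∎

**Proposition 14 (Rigidity).** *Suppose that, for a deterministic $C'<\infty$, almost surely $W(x,y;P)\le C'\operatorname{len}(P)$ for all curves $P\subset\mathcal D$ from $x$ to $y$. Then the regime is* of type $c$ *for some deterministic $c\ge0$, meaning that (6) holds in $\mathcal D$ with $D$ in place of $D_h$.*

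*Proof.* By assumption, every point is surrounded by small rings of small cost. So paths that end near the same point can be concatenated at negligible cost. In particular, $W(x,y):=\inf_{K\subset\mathcal D}W(x,y;K)$ is a pseudometric. Let $c\le C$ be the best deterministic constants such that $cD\le W\le CD$. If $c=C$, the transfer principle gives the same identity in small squares, and concatenation gives the proposition. So suppose that $c<C$, and put $c'=(c+C)/2$.

**Shortcuts occur at many levels.** For all large $T$, at least $T$ integers $j\in[-4T,-2T)$ satisfy
$$\mathbf P_j(\text{the view is regular and has a }c'\text{-shortcut})\ge\varepsilon_0/4.\tag{8}$$
Otherwise, for infinitely many $T$, Lemma 11 would apply to the event that the view is regular and has no $c'$-shortcut. Lemma 12(b) would then improve $c$.

Fix an integer $j_0$ with $e^{-\xi j_0}\le\Lambda^{-2}$. Fix $\kappa<1/(8\Lambda)$ such that $g:=(C-c')e^{-\xi j_0}/\Lambda-6C\kappa>0$.

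**Boxes where a shortcut can be created.** Let $j$ satisfy (8), and consider a view of level $j+j_0$. Place in $\operatorname{int}\mathbb S_3\setminus\mathbb S_2$ a number $N$ of boxes with distinct centres and a small radius $\varrho$, called *sites*. Let $\mathsf{Short}$ be the event that the level $j$ view of some site is regular and has a $c'$-shortcut.

Call the list of excursions at a site *favourable* if, given this list, the event in (8) has $\mathbf P_j$-probability at least $\varepsilon_0/8$. Each site is favourable with probability at least $\varepsilon_0/8$.

As $\varrho\to0$, the $N$ lists become independent in total variation. Indeed, when $M$ is large, with high probability only one excursion of $\eta$ in the concentric disk of radius $M\varrho$ meets a site. The ordered list is then determined by $\hat h$ near that disk. The restrictions of $\hat h$ to shrinking disks with distinct centres are asymptotically independent in total variation. We can thus fix $N$ and $\varrho$, independently of $j$, so that some site is favourable with probability at least $1-\varepsilon_0/4$.

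Given $h$ outside $\mathbb S_4$, the law of the field at a site is equivalent to its law under $\mathbf P$. So if some site is favourable, the conditional probability of $\mathsf{Short}$ is at least a positive function of the outside field that does not depend on $j$. Choose $p_1>0$ such that this function exceeds $2p_1$ with probability at least $1-\varepsilon_0/4$.

Condition (7) forces $D_h(x,y;\operatorname{int}\mathbb S_6)\ge2/\Lambda$, which restricts $(x,y,u,v)$ to a compact set. Let $\mathsf{Fit}$ be the event that the first $N'$ functions of the family in Lemma 13 satisfy $|(h,f)_\nabla|\le N'$ and include an adapted function for every such quadruple at every gate of a regular site. By compactness, $\mathbf P(\mathsf{Fit})\to1$ as $N'\to\infty$. For large $N'$, the annular event
$$E_{j+j_0}=\{\text{(R2) holds}\}\cap\big\{\mathbf P_{j+j_0}(\mathsf{Short}\cap\mathsf{Fit}\mid\eta,\ h\text{ outside }\mathbb S_4)\ge p_1\big\}$$
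therefore has probability at least $1-\varepsilon_0$. We apply Lemma 11 to these events.

**Nearly extremal geodesics.** Let $\varepsilon>0$. With positive probability some pair of points has $W>(C-\varepsilon)D$. By subdividing a nearly minimal curve, we may take the two points close to each other, and then rational. So there are deterministic points $z_1,z_2$, a closed square $\mathcal D'\subset\mathcal D$ around them, and $m>0$, such that
$$\mathbf X=\big(D(z_1,z_2),\,D(z_1,\partial\mathcal D'),\,W(z_1,z_2)\big)$$
lies with positive probability in the open set
$$\mathcal O=\{m<X_1<2m,\ X_1<X_2,\ X_3>(C-\varepsilon)X_1\}.$$
Choose a compact set $\mathcal O'\subset\mathcal O$ that carries half of this probability.

Consider grid boxes with $\mathfrak b\mathbb S_{20}\subset\mathcal D'\setminus\{z_1,z_2\}$. Define $\mathbf X^{\mathfrak b}$ like $\mathbf X$, using only curves and compact sets that avoid $\mathfrak b\mathbb S_6$. If $\mathfrak b$ has a level and a circuit as in (R2), a detour along the circuit shows that $|\mathbf X^{\mathfrak b}-\mathbf X|\le\delta_T$ for a deterministic $\delta_T\to0$. We define two events.

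- $\mathsf{Old}_{\mathfrak b}$: the box is good, $\mathbf X^{\mathfrak b}$ is within $\delta_T$ of $\mathcal O'$, and $D(z_1,\mathfrak b\mathbb S_4)+D(z_2,\mathfrak b\mathbb S_4)\le D_h(z_1,z_2;\mathcal D\setminus\mathfrak b\mathbb S_4)$.
- $\mathsf{New}_{\mathfrak b}$: the box has a level, $\mathbf X\in\mathcal O$, and every geodesic from $z_1$ to $z_2$ has a segment in $\mathfrak b\mathbb S_5$ whose ends satisfy $CD-W\ge g\,e^{\xi j(\mathfrak b)}$.

We claim that for large $T$, with $p_2>0$ independent of $\varepsilon$ and $T$,
$$\mathbb E\big[e^{\xi j(\mathfrak b)};\mathsf{New}_{\mathfrak b}\big]\ge p_2\,\mathbb E\big[e^{\xi j(\mathfrak b)};\mathsf{Old}_{\mathfrak b}\big].\tag{9}$$

The event $\mathsf{Old}_{\mathfrak b}$ depends only on $(\hat h,\eta)$, on $h$ outside $\mathfrak b\mathbb S_4$, and on $W$ outside $\mathfrak b\mathbb S_6$. Through (R2), it implies (7). By Proposition 8, given these data, $\mathsf{Short}\cap\mathsf{Fit}$ has probability at least $p_1$ on $\mathsf{Old}_{\mathfrak b}$.

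On the intersection of these events, one of $N'$ functions $f$ is adapted to the shortcut. Replace $h$ by $h+f$, and keep the curve, the costs in the gate of the shortcut, and the costs outside $\mathfrak b\mathbb S_6$. The conditional law of these costs is unchanged, because $f$ vanishes near the sets concerned. The Cameron–Martin density is bounded below because $|(h,f)_\nabla|\le N'$.

The level and $\mathbf X^{\mathfrak b}$ are unchanged, so $\mathbf X\in\mathcal O$ in the new configuration. In the units of the view, the ends of the segment given by Lemma 13 have $W\le c'D_h(u,v;\Gamma^+)+4C\kappa$, where $h$ is the old field. Since $D_h(u,v;\Gamma^+)\ge e^{-\xi j_0}/\Lambda$, the new configuration is in $\mathsf{New}_{\mathfrak b}$. Summing over $f$ proves (9).

**Counting.** Suppose that $\mathbf X\in\mathcal O'$ and that the conclusion of Lemma 11 holds. If a geodesic from $z_1$ to $z_2$ meets $\mathfrak b\mathbb S_1$ for a good box, then $\mathsf{Old}_{\mathfrak b}$ occurs. Its length in that square is at most $\Lambda e^{\xi j(\mathfrak b)}$ by (R2). Integrating along the geodesic gives
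$$\sum_{\mathfrak b}e^{\xi j(\mathfrak b)}\mathbf 1_{\mathsf{Old}_{\mathfrak b}}\ge\frac{c_0Tm}{2\Lambda}$$
on $\{\mathbf X\in\mathcal O'\}$, outside an event of vanishing probability.

On the other hand, the grid boxes split into at most $C_2T$ classes in each of which the squares $\mathfrak b\mathbb S_5$ are disjoint. By the triangle inequality, the deficits $CD-W$ of disjoint segments add up to at most $CD(z_1,z_2)-W(z_1,z_2)\le2\varepsilon m$. Hence
$$\sum_{\mathfrak b}e^{\xi j(\mathfrak b)}\mathbf 1_{\mathsf{New}_{\mathfrak b}}\le\frac{2C_2T\varepsilon m}g\,\mathbf 1_{\mathbf X\in\mathcal O}.$$
For small $\varepsilon$ and large $T$, these two bounds contradict (9). ∎

### 5.4 Choice of the normalization — proof of Proposition 10

For $s\in\mathbb N$, couple the word at $n=e^{\gamma s}$ with $(h,\eta)$ so that $Z^n-Z\to0$ in probability. Let $e^{\xi s}A(s)$ be the $(1-\varepsilon_0/2)$-quantile of the least cost of a ring of $\mathfrak b_0$. Let $e^{\xi s}B(s)$ be the $(\varepsilon_0/2)$-quantile of the least cost of a path in $\mathfrak b_0\mathbb A$ whose ends are at least half the radius of $\mathfrak b_0$ apart. By Lemma 7, $0<B(s)\le A(s)<\infty$ for large $s$. We write $[s_k,u_k]$ for the regime $(e^{\gamma s_k},u_ke^{\xi s_k})$.

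**Lemma 15.** *There are $\Lambda_1$ and $T_0$ such that, for $T\ge T_0$, $s\ge s_0(T)$ and admissible $\Sigma$,*
$$A(s)\le\Lambda_1\max_{j\in\Sigma}A(s+j),\qquad B(s)\ge\Lambda_1^{-1}\min_{j\in\Sigma}B(s+j).$$

*Proof.* Fix $T$, $\Sigma$ and a sequence $s_k\to\infty$. First take $u_k=\max_\Sigma A(s_k+j)$. For $j\in\Sigma$, with $\mathbf P_j$-probability at least $1-\varepsilon_0$, the view is regular and has a ring of cost at most $1$. Apply Lemmas 11 and 12(a) to four curves in the interiors of the rectangles that define a ring of $\mathfrak b_0$. The lengths of these curves are tight and do not depend on the regime. This bounds $\limsup A(s_k)/u_k$ by a universal constant when $T\ge T_0$.

Next take $u_k=\min_\Sigma B(s_k+j)$. With the same probability, the view is regular and every gate crossing costs at least $1$, so there is no $\Lambda^{-1}$-shortcut. Lemma 12(b) with $c=0$ bounds $\liminf B(s_k)/u_k$ from below in the same way. ∎

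*Proof of Proposition 10.* We use two observations.

(i) If $\limsup_k A(s_k+j)/u_k$ is bounded uniformly over $j<0$, then a subsequence of $[s_k,u_k]$ is of some type $c$. This follows from Lemmas 11 and 12(a) and Proposition 14.

(ii) There are constants $0<\beta<\alpha$ such that, if $[s_k,u_k]$ is of type $c$, then for each fixed $t$ all limit points of $A(s_k+t)/u_k$ and $B(s_k+t)/u_k$ lie in $[\beta c,\alpha c]$. Indeed, the shifted regimes have the same type, and we can take $\alpha,\beta$ from quantiles of $D$-lengths.

Iterating Lemma 15 with a large $T$ gives $A(s)\ge B(s)\ge e^{-o(s)}$. So for each $k$ the function $A(s)e^{s/k}$ is unbounded, and it reaches a new maximum at some $s_k\ge k$. Then (i) applies with $u_k=A(s_k)$, and (ii) shows that $c>0$. By (ii) again, the inequality
$$A(s)\le(2\alpha/\beta)\,B(s)\tag{10}$$
holds on arbitrarily long intervals.

Suppose now that (10) holds on $[s_k-T_k,s_k)$ with $T_k\to\infty$. Fix $T\ge T_0$, and let $\mu_k$ be a median of $B$ over $[s_k-4T,s_k-2T)$. Apply Lemma 15 to the lower and the upper half of these values. For $|t|\le T$ and large $k$, we get
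$$A(s_k+t)\le(2\alpha/\beta)\Lambda_1\mu_k\le(2\alpha/\beta)\Lambda_1^2B(s_k).$$
The constant does not depend on $T$, so (i) applies with $u_k=B(s_k)$. By (ii), the type satisfies $\beta c\le1\le\alpha c$, and $\limsup A(s_k)/B(s_k)\le\alpha/\beta$.

If (10) failed infinitely often, we could take for $s_k$ its first failures after longer and longer intervals, which is now impossible. So (10) holds for all large $s$, and the previous paragraph applies to every sequence $s_k\to\infty$.

Put $b(n)=e^{\xi s}B(s)$ with $s=\lfloor\gamma^{-1}\log n\rfloor$, and $b(n)=1$ for small $n$. By (ii), the limit points of $B(s+t)/B(s)$ lie in $[\beta/\alpha,\alpha/\beta]$ for every $t$. This gives (5). A regime $(n_k,b(n_k))$ differs from one of the form $[s_k,B(s_k)]$ by a bounded rescaling. So it has a subsequence of type $c$, with $c$ in a fixed compact subset of $(0,\infty)$.

The unit disks of the shifted regimes exhaust the plane. By the transfer principle, (6) holds for the internal metrics of small squares around all nonzero points. Subdividing curves and paths gives (6) away from $0$. For the lower bound we may delete the part of a path between its first and last visits to a small disk around $0$, since this disk has small $D_h$-diameter. ∎

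## 6 Tightness of the distances — proof of Theorems 1 and 3

Proposition 10 concerns paths whose ends are only approximately prescribed. It remains to control given vertices.

**Proposition 16.** *For every $p<\infty$, we have $\|\operatorname{dist}(v_0,v_m)\|_p\le C_p\,b(m)$.*

*Proof.* Let $\sigma_\ell\le0\le\tau_\ell$ be the visits of $R$ to $-\ell$ that are closest to $0$, so that $\sigma_{\ell+1}=\operatorname{par}(\sigma_\ell)$. Consider the disjoint union of $[\sigma_\ell,0]$ and $[0,\tau_\ell]$. It describes a branch of the dual tree with the forests on its two sides. Call a move *internal* if it is a step in one of the intervals, a chord with both ends in their union, an identification within $[\sigma_\ell,0]$, or an identification for $L^0$ within $[0,\tau_\ell]$. Internal moves are true moves.

Let $X_\ell$ be the least cost of an internal path between the two ends of $[\sigma_\ell,0]$. Then $X_\ell\le\ell$. If we split the branch into $N$ nearly equal parts, then
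$$X_\ell\le X^{(0)}+\dots+X^{(N-1)},$$
where the $X^{(j)}$ are independent and are distributed as $X_{\ell'}$ with $|\ell'-\ell/N|\le1$.

Put $\beta(\ell)=b(\ell^2)$. Since $d<6$, we can fix $\theta\in(1/3,2/d)$ and take any $p$ with $1/3+1/p<\theta$. By (5), $\beta(\ell')\le C(\ell'/\ell)^\theta\beta(\ell)$ for $\ell'\le\ell$. Let $M_q(\ell)=\max_{1\le\ell'\le\ell}\|X_{\ell'}\|_q/\beta(\ell')$.

**Reduction to the first moment.** Rosenthal's inequality gives, for $\ell\ge N$,
$$\|X_\ell\|_p/\beta(\ell)\le C_pN^{1-\theta}M_1(\ell)+C_pN^{1/p-\theta}M_p(\ell).$$
Taking $N$ large, we obtain
$$M_p(\ell)\le C(1+M_1(\ell)).\tag{11}$$

**Few parts of the branch are needed.** We claim that for all $N$ and $\varepsilon>0$ there is a constant $H$ such that
$$\limsup_{\ell\to\infty}\mathbb P\Big(X_\ell>H\beta(\ell)+C\varepsilon^{-1}N^{1/3}\max_jX^{(j)}\Big)\le\varepsilon,\tag{12}$$
where $C$ is absolute. Take $n=\ell^2$ and a subsequence as in Proposition 10. Let $s_j<0<t_j$ be the limits of $\sigma_{\lfloor j\ell/N\rfloor}/n$ and $\tau_{\lfloor j\ell/N\rfloor}/n$.

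Let $\Omega$ be the open set of points whose preimages under $\eta$ all lie in $(s_N,0)\cup(0,t_N)$ and are not related by $\sim_L$ across time $0$. By Lemma 7(a), moves located in a compact subset of $\Omega$ are eventually internal. By Lemma 6(a), for $0<j<N$ the point $z_j=\eta(s_j)$ has fibre $\{s_j,t_j\}$, so it lies in $\Omega$.

Call $j$ *pinched* if $j\in\{0,N-1\}$, or if both $[s_{j+1},s_j]$ and $[t_j,t_{j+1}]$ contain a cut time from $0$. The range of a stable subordinator of index $2/3$ meets $[j,j+1]$ with probability $O(j^{-1/3})$, and the two sides are independent. So the mean number of pinched indices is $O(N^{1/3})$.

If $j$ is not pinched, then $z_j$ and $z_{j+1}$ lie in the same component of $\Omega$. To see this, suppose that a neighbourhood $I$ of $[s_{j+1},s_j]$ contains no cut time from $0$; the other case is symmetric. Choose a rational $a>s_N$ so close to $s_N$ that $\mathsf R_a<\inf_I\mathsf R$. Then $I$ contains no cut time from $a$ either. Apply Lemma 6(c) to $\Omega_{a,0}\subset\Omega$, using times near $s_j$ and $s_{j+1}$ whose fibres are singletons.

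Now consider a maximal string $j_1\le j<j_2$ of unpinched indices. Put small rings in $\Omega$ around $z_{j_1}$ and $z_{j_2}$, and join them by a path that follows a curve of finite length in $\Omega$. By (6), the total cost divided by $\beta(\ell)$ is asymptotically bounded by a finite function of $(h,\eta)$ that does not depend on the subsequence. The optimal path for $X^{(j_1)}$ meets the first ring, and the one for $X^{(j_2-1)}$ meets the second. So the string is crossed at an extra cost of at most $2\max_jX^{(j)}$. Each pinched index costs at most $\max_jX^{(j)}$. Markov's inequality gives (12).

**Closing the recursion.** For large $\ell$, (12) and Cauchy–Schwarz give
$$\mathbb EX_\ell/\beta(\ell)\le H+\big(C\varepsilon^{-1}N^{1/3+1/p-\theta}+\sqrt{2\varepsilon}\big)M_p(\ell).$$
Choose $\varepsilon$ small and then $N$ large. By (11), the right side is at most $H+\frac12(1+M_1(\ell))$. So $M_1$ is bounded, and hence so is $M_p$.

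Dyadic chaining now shows that $Y_\ell=\max_{\ell'\le\ell}\operatorname{dist}(v_0,v_{\sigma_{\ell'}})$ satisfies $\|Y_\ell\|_p\le C_p\beta(\ell)$. Let $Y'_\ell$ be the same variable seen from time $m$. If $\ell$ exceeds the oscillation of $R$ on $[0,m]$, then the iterates of $\operatorname{par}$ from $0$ and from $m$ merge within $\ell$ steps. In that case $\operatorname{dist}(v_0,v_m)\le Y_\ell+Y'_\ell$. The oscillation divided by $\sqrt m$ has Gaussian tails, so Hölder's inequality and (5) finish the proof. ∎

*Proof of Theorem 3.* By Proposition 16, stationarity, (5) and Kolmogorov's criterion, the functions $\operatorname{dist}(v_{\lfloor ns\rfloor},v_{\lfloor nt\rfloor})/b(n)$ are tight, with continuous limits. Let $\mathfrak d$ be a limit along a subsequence as in Proposition 10. By Lemma 7(a), $\mathfrak d$ vanishes on the fibres of $\eta$, so it defines a continuous pseudometric on $\mathbb C$.

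The upper bound in (6), with continuity at $0$, gives $\mathfrak d\le cD_h$. The lower bound, applied to a discrete geodesic stopped when it leaves a large disk, gives $\mathfrak d\ge cD_h$. Proposition 16 gives convergence of moments. In particular $\mathfrak a(n)/b(n)\to c$ along the subsequence. So with the normalization $\mathfrak a(n)$, every subsequential limit equals $D_h$. ∎

*Proof of Theorem 1.* By Theorem 3 and the scaling of the cone,
$$\frac{\mathfrak a(tn)}{\mathfrak a(n)}\longrightarrow\frac{\mathbb ED_h(0,\eta(t))}{\mathbb ED_h(0,\eta(1))}=t^{1/d}.$$
By the lower bound in (6), for each $r$ the times $i$ with $\operatorname{dist}(v_0,v_i)\le r\mathfrak a(n)$ satisfy $|i|\le Mn$ with high probability when $M$ is large. On such time intervals, the correspondence between $v_{\lfloor nt\rfloor}$ and $\eta(t)$ has vanishing distortion by Theorem 3.

Each vertex is first visited at exactly one letter $\mathtt o$. These letters have density $5/(14\nu_*)$, and $\eta$ maps Lebesgue measure to $\mu_h$. This gives the stated convergence for $\mathfrak t$, with $a_n=\mathfrak a(14\nu_*n/5)$.

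Finally, the limit is a function of $Z$, and by (2) the walk $Z^n$ is asymptotically independent of any fixed event of the word. So the convergence persists under the conditioning of Theorem 2, which turns $\mathfrak t$ into $\mathfrak t_\infty$. ∎

## Appendix A. Exceptional times of $Z$ — proof of Lemma 6

(a) Write $\mathsf R=c\,\mathsf L+\mathsf B$, where $\mathsf B$ is a Brownian motion independent of $\mathsf L$. Let $t$ be the hitting time. Seen from $t$, the process $\mathsf L$ is locally a Bessel process of dimension three on the left and a Brownian motion on the right. So on each side there is an $\mathsf L$-measurable sequence $u\to0$ along which $|\mathsf L_{t+u}-\mathsf L_t|/\sqrt{|u|}$ is bounded. Along that sequence, $(\mathsf B_{t+u}-\mathsf B_t)/\sqrt{|u|}$ is almost surely unbounded below. Hence $t$ is not a record of $\mathsf R$. The same proof applies when the level is the minimum of $\mathsf L$ over an interval $[a',a]$.

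(b) A time $t$ in both sets has times $s_L,s_R<t$ with $s_L\sim_Lt$ and $s_R\sim_Rt$, such that $Z\ge Z_t$ coordinatewise on $[s_L\wedge s_R,t]$. If $s_R<s_L$, then $s_L$ is a local minimum of $\mathsf L$, and $t$ is the first return to its level. This is excluded by the last sentence of (a). The case $s_L<s_R$ is symmetric. If $s_L=s_R=s$, then $\eta([s,t])$ meets the rest of the curve only at $\eta(t)$. This would disconnect the plane minus a point.

(c) We first show that no time is a left record of $\mathsf L$ and a right record of $\mathsf R$, adapting Burdzy's argument for points of increase [Bur90]. By scaling, it suffices to exclude a running minimum time $t\in[0,1]$ of $\mathsf L$ with $\mathsf R\ge\mathsf R_t$ on $[t,t+1]$.

Put $U_0=0$. Let $V_k$ be the first time after $U_k$ at which $\mathsf R<\mathsf R_{U_k}-\varepsilon$, capped at $U_k+1$. Let $U_{k+1}$ be the next running minimum time of $\mathsf L$. If such a time $t$ exists, then $V_k=U_k+1$ for some $k$ with $U_k\le1$. Each trial achieves this with probability $O(\varepsilon)$.

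For each dyadic $u\in[\varepsilon^2,1/4]$, the event $\{V_0\in[u,2u),\ \mathsf L_{V_0}\ge\sqrt u\}$ has probability at least $c\varepsilon/\sqrt u$. Given this event, $U_1>1$ with probability at least $c\sqrt u$. So $\mathbb P(U_1>1)\ge c\varepsilon\log(1/\varepsilon)$. The mean number of trials is at most the inverse of this probability. Hence $t$ exists with probability $O(1/\log(1/\varepsilon))$, which tends to $0$.

Now let $F=\eta((-\infty,a])\cup\{\infty\}$ and $F'=\eta([b,\infty))\cup\{\infty\}$. For a finite point of $F\cap F'$, take a shortest chain of relations $t_0,\dots,t_k$ in its fibre with $t_0\le a$ and $t_k\ge b$. The relations alternate in type, and the intermediate times lie in $(a,b)$.

Suppose that $k\ge2$. By what we have just proved, the two neighbours of each intermediate time lie on the same side of it. So $t_2\in(t_0,t_1)$. By minimality and induction, each $t_{i+2}$ lies strictly between $t_i$ and $t_{i+1}$. The chain then never reaches $b$, which is absurd. Hence $k=1$.

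Thus $F\cap F'$ consists of $\infty$ and two curves that tend to $\infty$. One is traced by the last visits of $\mathsf L$ before $a$ to the levels at most $\min_{[a,b]}\mathsf L$, and the other is its analogue for $\mathsf R$. So $F\cap F'$ is connected. By the assumption on cut times, neither $F$ nor $F'$ separates two points of $\eta(I)\cap\Omega_{a,b}$. By Janiszewski's theorem, neither does $F\cup F'$. ∎
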